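\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\F{\mathbb{F}}
\newcommand\eps{\varepsilon}
\newcommand\tG{\tilde G}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title{Random expanders in finite simple groups of Lie type\\ of unbounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
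\maketitle

\begin{abstract}
We prove that a bounded number of random elements of a finite simple group of Lie type define, with high probability, an expanding Cayley graph. Neither the number of elements nor the spectral gap depends on the rank or on the field. The main tool is an inequality which compares two generating sets that differ by a matrix of small rank.
\end{abstract}

\section{Introduction and statement of results}

Breuillard, Green, Guralnick and Tao \cite{bggt} showed that random Cayley graphs of finite simple groups of Lie type are expanders, with constants depending on the rank. In this paper we remove the dependence on the rank, as soon as the number of generators exceeds an absolute constant. We use the same two-sided notion of expansion as they do, and the \emph{rank} of a group of Lie type is that of the ambient algebraic group.

\begin{definition}[Spectral expansion]
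A tuple $(x_1,\dots,x_k)$ in a finite group $G$ is \emph{$\eps$-expanding} if
\[ \Big\| \frac1{2k}\sum_{i=1}^k \big(\rho(x_i)+\rho(x_i^{-1})\big)\Big\| \leq 1-\eps \]
for every non-trivial irreducible unitary representation $\rho$ of $G$. This says that the normalised adjacency operator of the Cayley graph has norm at most $1-\eps$ on functions of mean zero.
\end{definition}

\begin{theorem}[Random tuples expand, uniformly in the rank]\label{main}
There are absolute constants $k_0,\eps,\delta,C>0$ with the following property. Let $G$ be any finite simple group of Lie type, let $r$ be its rank, and let $k\geq k_0$. Then $k$ independent uniformly random elements of $G$ are $\eps$-expanding with probability at least $1-C|G|^{-\delta/r}$.
\end{theorem}

Since $\log|G|\gg r^2$, this probability tends to $1$ whenever $|G|\to\infty$. For fixed $k$ the error term is best possible up to the values of $C$ and $\delta$. Indeed, $G$ has a proper parabolic subgroup of index $|G|^{O(1/r)}$, which contains all $k$ elements with probability $|G|^{-O(k/r)}$.

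Expanders have logarithmic diameter and mixing time. We therefore obtain Babai's conjecture for boundedly many random generators of these groups, with the optimal order of magnitude.

\begin{corollary}
With probability at least $1-C|G|^{-\delta/r}$, the Cayley graph of a finite simple group of Lie type $G$ with respect to $k_0$ random elements has diameter and mixing time $O(\log|G|)$, with an absolute implied constant.
\end{corollary}

The earlier results closest to Theorem \ref{main} are the following.

\begin{enumerate}
\item Alon and Roichman \cite{ar} proved that $O(\log|G|)$ random elements of any finite group $G$ are expanding.
\item Bourgain and Gamburd \cite{bg} proved that random pairs expand in $\SL_2(\F_p)$. By \cite[Theorem 1.2]{bggt}, a random pair in a finite simple group of Lie type of rank $r$ is $\eps_r$-expanding with probability at least $1-C_r|G|^{-\delta_r}$, where $\eps_r,\delta_r,C_r>0$ depend only on $r$.
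\item Becker and Breuillard \cite{bb} have recently shown that, over $\F_q$, the exceptional generating pairs fall into $O_{r,\delta}(q^\delta)$ conjugacy classes for any $\delta>0$, and that there are none at all for most primes $q$. Their spectral gap also depends on $r$.
\item Every finite simple group of Lie type has \emph{some} expanding tuple, with absolute constants \cite{kln,suzuki}. In large rank these tuples are specially constructed, and there are also generating sets of bounded size that do not expand \cite{lw}.
\item For classical groups of large rank over $\F_q$, Eberhard and Jezernik \cite{ej} proved that $q^{O(1)}$ random elements give diameter at most $q^2r^{O(1)}$. For bounded $q$, in the non-orthogonal cases, three random elements give diameter $r^{O(1)}$; see \cite{ej,ghs,eberhard}. These results do not give a uniform spectral gap for the Cayley graph.
\end{enumerate}

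As far as we know, Theorem \ref{main} is new for every family of unbounded rank, for instance for $\SL_n(\F_2)$. The method of \cite{bg,bggt,bb} relies on a product theorem and on quasirandomness, and the exponents in both deteriorate as the rank grows. We quote \cite{bggt} for groups of bounded rank. In large rank we argue differently, and use neither a product theorem nor any information about maximal subgroups. The one deep ingredient there is a character bound of Larsen and Tiep \cite{lt}.

\medskip
\emph{Remark.} One expects Theorem \ref{main} to hold with $k_0=2$, and we do not prove this. Our argument consumes a new independent generator at each of boundedly many steps, and we have not tried to minimise their number. Nor do we treat the alternating groups. For these, expanding pairs have recently been constructed, but the random case is open \cite{reiner}.

\medskip
\textsc{Notation.} Implied constants are absolute, and so are the positive constants $c,c_0,c_1,\dots$; the value of $c$ may change from one occurrence to the next. Random elements of a finite set are uniform and independent unless we say otherwise. We write $\rk A$ for the rank of a linear map. For an operator on a finite-dimensional Hilbert space, $\tr$ is the \emph{normalised} trace, so that $\tr 1=1$, and $\|\cdot\|_{\mathrm{HS}}$ is the usual, unnormalised, Hilbert--Schmidt norm.

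\section{An outline of the argument}\label{outline}

By \cite[Theorem 1.2]{bggt} we may concentrate on groups of large rank. Then $G=\tG/Z(\tG)$, where $\tG$ is one of the quasisimple groups $\SL(V)$, $\SU(V)$, $\Sp(V)$, $\Omega(V)$. Here $V$ has dimension $N>r$ over a field $\F$ of order $Q$, with $Q=q^2$ in the unitary case and $Q=q$ otherwise. In the last three cases $V$ carries a non-degenerate form $(\cdot,\cdot)$, the odd-dimensional orthogonal groups in characteristic two being regarded as symplectic groups.

\emph{From now on $N$ is larger than a suitable absolute constant.} An event holds \emph{with high probability} if it fails with probability at most $Q^{-cN}$. As $|\tG|\leq Q^{N^2}$ and $N\leq 2r+1$, this is the kind of bound required in Theorem \ref{main}.

For a tuple $S$ in a finite group and a finite-dimensional unitary representation $\pi$, put
\[ \Delta_S=\sum_{s\in S}(1-\pi(s))^*(1-\pi(s)), \]
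and let $\nu_\pi(S,\eps)$ be the proportion of the eigenvalues of $\Delta_S$ that lie in $[0,\eps]$. It can only decrease if $S$ is enlarged or $\eps$ is reduced. In the spirit of Sarnak and Xue \cite{sx}, we first show that small eigenvalues are rare and only afterwards that they are absent.

Let $\pi_t$ be the permutation representation of $\tG$ on $V^t$, and write $\nu_t$ for $\nu_{\pi_t}$. We have
\begin{equation}\label{char}
\tr\pi_t(g)=Q^{-t\rk(g-1)}.
\end{equation}
We shall prove the following three statements, in which all constants are absolute and lie in $(0,1]$.

\begin{proposition}[Vectors]\label{vectors}
There are $\eps_0,\gamma$ such that, with high probability, a random triple $S$ in $\tG$ satisfies $\nu_1(S,\eps_0)\leq Q^{-\gamma N}$.
\end{proposition}

\begin{proposition}[Tuples of vectors]\label{tuples}
There are $\eps_1,\kappa$ such that, with high probability, a random quadruple $S$ in $\tG$ satisfies $\nu_t(S,\eps_1)\leq Q^{-\kappa tN}$ for all integers $1\leq t\leq\kappa N$.
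\end{proposition}

\begin{proposition}[Irreducible representations]\label{irreps}
There are $\eps_2,\alpha$ such that, with high probability, a random quadruple $S$ in $G$ satisfies $\nu_\rho(S,\eps_2)\leq(\dim\rho)^{-\alpha}$ for all irreducible representations $\rho$ of $G$.
\end{proposition}

Theorem \ref{main} follows quickly from the last of these. A vector that is almost invariant under $S$ lies near a subspace of dimension at most $(\dim\rho)^{1-\alpha}$. By Schur orthogonality, no vector near this subspace is almost invariant under $O(1/\alpha)$ further random elements.

The central step is Proposition \ref{tuples}. It concerns random words of length up to about $\log|G|$, far too long for one to follow a vector through the word while revealing the generators. Instead we compare two tuples $(S,x)$ and $(S,x\tau)$, where $\tau-1$ has small rank. If both have many almost invariant vectors, then so does their joint action on the tensor product. Consequently, for suitable random words $W$, the matrices $W(x)$ and $W(x\tau)$ are too often close to each other in the rank metric. But $W(x\tau)W(x)^{-1}$ is a product of conjugates of $\tau^{\pm1}$, and Proposition \ref{vectors} is enough to show that the ranks of these conjugates essentially add up. This is so for \emph{every} $x$. Thus $x$ and $x\tau$ are seldom both exceptional, which forces the exceptional set to be small.

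The comparison is set up in Sections \ref{coupling-sec} and \ref{perturb-sec}. The three propositions are proved in Sections \ref{vectors-sec}, \ref{tuples-sec} and \ref{final-sec} respectively, and the last of these sections also completes the proof of Theorem \ref{main}.

\section{A coupling inequality}\label{coupling-sec}

This section applies to any finite group. For a tuple $S$ of length $k\leq4$, let
\[ \mu_S=\frac12\delta_1+\frac1{4k}\sum_{s\in S}(\delta_s+\delta_{s^{-1}}) \]
be the lazy random walk, and let $\mu_S^n$ be its $n$-th convolution power. The operator $\pi(\mu_S)=1-\Delta_S/4k$ has spectrum in $[0,1]$. Hence, for $0<\eps\leq1$,
\begin{equation}\label{heat}
e^{-\eps n}\,\nu_\pi(S,\eps)\ \leq\ \tr\pi(\mu_S^n)\ \leq\ \nu_\pi(S,\eps)+e^{-\eps n/16}.
\end{equation}
Given $n,M\geq1$, let $g_1,\dots,g_{2M}$ be independent with law $\mu_S^{2n}$, and put
\begin{equation}\label{word}
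W(x)=g_1xg_2x^{-1}\,g_3xg_4x^{-1}\cdots g_{2M-1}xg_{2M}x^{-1}.
\end{equation}

\begin{lemma}[Coupling inequality]\label{coupling}
For all group elements $x,x'$ and all $0<\eta\leq1$,
\[ \nu_\pi\big((S,x),\tfrac\eta{144}\big)\,\nu_\pi\big((S,x'),\tfrac\eta{144}\big)\leq 4^Me^{4\eta nM}\,\E\big[\tr\pi(W(x))\,\tr\pi(W(x'))\big], \]
where the same $g_i$ are used in $W(x)$ and in $W(x')$.
\end{lemma}

\begin{proof}
Let $E,E'$ be the spectral subspaces of $\Delta_{(S,x)},\Delta_{(S,x')}$ for the interval $[0,\eta/144]$. Let $\Pi=\pi\otimes\pi$ be the diagonal representation, and put $X=\pi(x)\otimes\pi(x')$. For unitaries $u,u'$ we have
\[ \|(u\otimes u')\xi-\xi\|^2\leq2\|(u\otimes1)\xi-\xi\|^2+2\|(1\otimes u')\xi-\xi\|^2. \]
So every unit vector $\xi\in E\otimes E'$ satisfies
\[ \sum_{s\in S}\|\Pi(s)\xi-\xi\|^2+\|X\xi-\xi\|^2\leq\frac\eta{36}. \]
Let $P$ be the spectral projection for $[0,\eta]$ of the operator $\Delta_S$ in the representation $\Pi$. Then $\|P\xi-\xi\|\leq\frac16$ and $\|X\xi-\xi\|\leq\frac16$, so $\|PXP\xi\|\geq\frac12$. By the minimax principle, $PXP$ has at least $\dim E\dim E'$ singular values of size at least $\frac12$.

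The positive semidefinite operator $A=\Pi(\mu_S^n)$ commutes with $P$ and is at least $e^{-\eta n}$ on its range. Hence $P=YA=AY$ for some $Y$ with $\|Y\|\leq e^{\eta n}$, and $PXP=Y(AXA)Y$. It follows that $AXA$ has at least $\dim E\dim E'$ singular values of size at least $\frac12e^{-2\eta n}$. On the other hand, the mean $2M$-th power of its singular values is
\[ \tr\big((AXA^2X^{-1}A)^M\big)=\tr\big((A^2XA^2X^{-1})^M\big)=\E\big[\tr\pi(W(x))\,\tr\pi(W(x'))\big].\qedhere \]
\end{proof}

\section{Perturbations of small rank}\label{perturb-sec}

We return to the classical group $\tG$, which acts on $V$ and, contragrediently, on $V^*$. For $g,h\in\tG$ the rank of $g-h$ is the same in both actions. We begin with a standard consequence of Witt's theorem; sharper versions are in \cite[Section 2]{lt}.

\begin{lemma}[Revealing one value]\label{orbit}
Let $D$ be a subspace of $V$ of dimension $j\leq N/4$, and let $v\notin D$. If $x\in\tG$ is random then, conditionally on $x|_D$, the vector $xv$ takes any given value with probability at most $Q^{j+4-N}$. The same holds in $V^*$.
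\end{lemma}

\begin{proof}
We must show that the orbit of $v$ under the pointwise stabiliser of $D$ has at least $Q^{N-j-4}$ elements. For $\SL(V)$ the orbit is the complement of $D$, both in $V$ and in $V^*$. In the other cases the form gives an equivariant semilinear bijection $V\to V^*$, so we need only consider $V$. Let $\phi$ be the quadratic form in the orthogonal case, and $\phi(y)=(y,y)$ otherwise.

The space $(D+\F v)^\perp$ has a non-degenerate subspace of dimension at least $N-2j-2\geq3$, so it contains a hyperbolic pair $e,f$. For each of the $Q^{N-j-2}$ vectors $y$ orthogonal to $D$, $e$ and $f$, we can choose $\lambda\in\F$ so that $v'=v+y+\lambda e+f$ has $\phi(v')=\phi(v)$. We have $v'-v\in D^\perp$, and $v'\notin D$ because $(v',e)\neq0$. By Witt's theorem \cite[Proposition 2.1.6]{kl}, some isometry of $V$ fixes $D$ pointwise and sends $v$ to $v'$. Distinct $y$ give distinct $v'$, and $\tG$ has index at most $Q^2$ in the isometry group.
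\end{proof}

We shall need an abelian unipotent subgroup. Put $m_0=\lfloor N/10\rfloor$ and choose mutually orthogonal hyperbolic pairs $e_i,f_i$, $1\leq i\leq m_0$, with orthogonal complement $V_0$. For $\SL(V)$, take any independent vectors and any complement. Let $\iota\colon\F^{m_0}\to V$ send the standard basis to the $e_i$, and let $\omega\colon V\to\F^{m_0}$ record the coordinates along the $f_i$, so that $\omega\iota=0$. Let $\mathcal X$ be the space of $m_0\times m_0$ matrices over $\F_q$ that are symmetric if $\tG=\Sp(V)$, and alternating otherwise. Then
\begin{equation}\label{unip}
u(X)=1+\iota X\omega\qquad(X\in\mathcal X)
\end{equation}
is a product of root elements of $\tG$. Moreover $u(X)^{-1}=u(-X)$ and $\rk(u(X)-1)=\rk X$.

For $\tau\in\tG$, write $U_\tau$ and $U_\tau^*$ for the images of $\tau-1$ in $V$ and $V^*$. Thus $U_\tau^*$ is the annihilator of the fixed space of $\tau$ in $V$. Neither subspace changes when $\tau$ is inverted.

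\begin{lemma}[Rank of a product]\label{rank}
For $\tau_1,\dots,\tau_L\in\tG$,
\[ \rk(\tau_1\cdots\tau_L-1)\geq\dim\sum_iU_{\tau_i}+\dim\sum_iU^*_{\tau_i}-\sum_i\rk(\tau_i-1). \]
\end{lemma}

\begin{proof}
The identity $\tau_1\cdots\tau_L-1=\sum_i(\tau_i-1)\tau_{i+1}\cdots\tau_L$ expresses this map as a composite $V\to\bigoplus_iU_{\tau_i}\to V$. By descending induction on $i$, the kernel of the first map is the common fixed space of the $\tau_i$, so its rank is $\dim\sum U^*_{\tau_i}$. The second map is summation, and its kernel has dimension $\sum\rk(\tau_i-1)-\dim\sum U_{\tau_i}$.
\end{proof}

Now fix $S,n,M$ and $x$, and let the $g_i$ be as in \eqref{word}. Define
\begin{equation}\label{prefix}
p_0=x,\qquad p_i=\begin{cases}p_{i-1}\,x^{-1}g_ix&(i\text{ odd}),\\ p_{i-1}\,g_i&(i\text{ even}).\end{cases}
\end{equation}
Substituting $x\tau$ for $x$ in \eqref{word} gives
\begin{equation}\label{quotient}
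W(x\tau)W(x)^{-1}=(p_1\tau p_1^{-1})(p_2\tau^{-1}p_2^{-1})\cdots(p_{2M}\tau^{-1}p_{2M}^{-1}).
\end{equation}
If $\rk(\tau-1)=m$, we say that $(g_1,\dots,g_{2M})$ \emph{spreads} $\tau$ when
\[ \dim\sum_{i=1}^{2M}p_iU_\tau\geq\tfrac32Mm\qquad\text{and}\qquad\dim\sum_{i=1}^{2M}p_iU^*_\tau\geq\tfrac32Mm. \]

\begin{proposition}[Adding one generator]\label{step}
Let $S$ be a tuple of at most three elements of $\tG$, let $n,M\geq1$, and let $m\leq N/10$ be a positive multiple of $4$. Suppose that, for every $x\in\tG$ and every conjugacy class $\mathcal C$ of elements with $\rk(\tau-1)=m$, all but a proportion $\beta$ of the $\tau\in\mathcal C$ are spread with probability at least $1-\theta$. Then, for each $t\geq1$ and $0<\eta\leq1$, a random $x\in\tG$ satisfies
\begin{equation}\label{stepbound}
\nu_t\big((S,x),\tfrac\eta{144}\big)^2\leq4^Me^{4\eta nM}\big(\theta+Q^{-tMm}\big)
\end{equation}
with probability at least $1-(\beta+Q^{-N/2})^{1/2}$.
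\end{proposition}

\begin{proof}
Let $\mathcal B$ be the set of $x$ for which \eqref{stepbound} fails, and let $\rk(\tau-1)=m$. Whenever $\tau$ is spread, \eqref{quotient} and Lemma \ref{rank} give
\[ \rk(W(x)-1)+\rk(W(x\tau)-1)\geq\rk\big(W(x\tau)-W(x)\big)\geq Mm. \]
So if $\tau$ is spread with probability at least $1-\theta$, then by \eqref{char}
\[ \E\big[\tr\pi_t(W(x))\,\tr\pi_t(W(x\tau))\big]\leq\theta+Q^{-tMm}, \]
and Lemma \ref{coupling} shows that $x$ and $x\tau$ do not both lie in $\mathcal B$.

By \eqref{unip} there is $\sigma_0\in\tG$ with $\rk(\sigma_0-1)=m/2$. Let $\sigma,\sigma'$ be random conjugates of $\sigma_0$, let $y\in\tG$ be random, and put $x=y\sigma$ and $\tau=\sigma^{-1}\sigma'$. Then $x$ is independent of $\tau$, and the law of $\tau$ is invariant under conjugation. By Lemma \ref{orbit}, we have $U_\sigma\cap U_{\sigma'}=0$ and $U^*_\sigma\cap U^*_{\sigma'}=0$ outside an event of probability at most $2Q^{m+4-N}\leq Q^{-N/2}$. In that case $\rk(\tau-1)=m$ by Lemma \ref{rank}. Therefore
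\[ \beta+Q^{-N/2}\geq\P(x\in\mathcal B,\ x\tau\in\mathcal B)=\E_y\big[\P_\sigma(y\sigma\in\mathcal B)^2\big]\geq\big(|\mathcal B|/|\tG|\big)^2.\qedhere \]
\end{proof}

In both applications of this proposition we use the following union bound. Suppose that each of $2M$ successive steps is \emph{bad} with probability at most $p\leq1$, conditionally on the previous steps. Then
\begin{equation}\label{tail}
\P(\text{more than $M/2$ steps are bad})\leq4^Mp^{M/2}.
\end{equation}

\section{The action on vectors}\label{vectors-sec}

Here we prove Proposition \ref{vectors}. Let $a,b\in\tG$ be random. By Kesten's theorem \cite{kesten}, the lazy random walk of length $n$ on the free group $F_2$ gives each element probability at most $\varrho^n$, where $\varrho=\frac12+\frac{\sqrt3}4<1$. Small and large fields need different arguments.

\medskip
\textsc{Small fields.} Our starting point is the trajectory argument of Broder and Shamir \cite{bs}, whose version for classical groups appears in \cite{ej}.

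\begin{lemma}[Short words]\label{short}
With high probability, $\rk(w(a,b)-1)>N/4$ for every non-trivial $w\in F_2$ of length at most $N/20$.
\end{lemma}

\begin{proof}
Write $w=s_\ell\cdots s_1$ in reduced form, fix $v_0\neq0$, and put $v_i=s_iv_{i-1}$. Condition on $v_0,\dots,v_{i-1}$, assumed linearly independent. Since $s_{i-1}\neq s_i^{-1}$, this prescribes $s_i$ only on a subspace of the span of $v_0,\dots,v_{i-2}$. By Lemma \ref{orbit}, $v_i$ lies in the span of $v_0,\dots,v_{i-1}$ with probability at most $Q^{2i+3-N}$. Summing over $i$ gives $\P(w(a,b)v_0=v_0)\leq Q^{-N/2}$.

Averaging over $v_0\in V$, we get $\E\,Q^{-\rk(w(a,b)-1)}\leq2Q^{-N/2}$. So the rank is at most $N/4$ with probability at most $2Q^{-N/4}$. There are at most $4^{N/20}\leq Q^{N/10}$ words to consider.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vectors} when $q<N^8$]
Fix $S=(a,b)$ satisfying the conclusion of Lemma \ref{short}. We apply Proposition \ref{step} with
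\[ n=\lfloor N/80\rfloor,\qquad M=\lceil\log Q\rceil,\qquad m=4\lfloor N/(200M)\rfloor. \]
Thus $M\leq2\log Q=O(\log N)$ and $N/100\leq Mm\leq N/50$. Fix $x$ and $\mathcal C$. We argue in $V$; the argument in $V^*$ is identical.

Each $g_i$ is the value of a word of length at most $N/40$. The values of two distinct reduced words of this length differ by a matrix of rank greater than $N/4$. So for any endomorphism $Y$ at most one such word $w$ has $\rk(w(a,b)-Y)\leq N/8$, and
\[ \P\big(\rk(g_i-Y)\leq N/8\big)\leq\varrho^{2n}\leq e^{-c_1N}. \]
Call step $i$ bad if $\rk(p_i-Y)\leq N/8$ for some $Y$ in the linear span of $p_1,\dots,p_{i-1}$. By \eqref{prefix}, given $g_1,\dots,g_{i-1}$ this has probability at most $Q^{2M}e^{-c_1N}\leq e^{-c_1N/2}$. By \eqref{tail}, the set $I$ of steps that are not bad has size at least $3M/2$, except with probability at most $4^Me^{-c_1NM/4}\leq Q^{-c_1N/8}$. By considering the last non-zero coefficient, we see that every non-trivial linear combination of the $p_i$, $i\in I$, has rank greater than $N/8$.

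Now fix the $g_i$ and let $\tau=y\tau_0y^{-1}$ be random in $\mathcal C$. Let $u_1,\dots,u_m$ be the image under $y$ of a fixed basis of $U_{\tau_0}$. If the sum $\sum_{i\in I}p_iU_\tau$ is not direct, then $\sum_lA_lu_l=0$ for some linear combinations $A_1,\dots,A_m$ of the $p_i$, $i\in I$, not all trivial. There are at most $Q^{2Mm}$ choices for these. For each choice take the last $l$ with $A_l\neq0$. Given $u_1,\dots,u_{l-1}$, the vector $u_l$ must lie in one coset of $\ker A_l$. By Lemma \ref{orbit}, the sum therefore fails to be direct with probability at most
\[ Q^{2Mm}\cdot Q^{7N/8}\cdot Q^{m+4-N}\leq Q^{-N/20}. \]

Hence the probability, over both $\tau$ and the $g_i$, that $\tau$ is not spread is at most $Q^{-2c_2N}$, for some $c_2\leq1/100$. By Markov's inequality the hypothesis of Proposition \ref{step} holds with $\beta=\theta=Q^{-c_2N}$. Take $t=1$ and $\eta=c_2$. Then $4^Me^{4\eta nM}\leq Q^{3+c_2N/10}$, so with high probability a random $x$ satisfies
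\[ \nu_1\big((a,b,x),c_2/144\big)^2\leq2Q^{3+c_2N/10-c_2N}\leq Q^{-c_2N/2}.\qedhere \]
\end{proof}

\textsc{Large fields.} As in \cite{bggt}, we use the fact that the degree of a word map is linear in the length of the word. The Schwartz--Zippel lemma would save only one power of $q$, whereas we need to save $cN$ of them. We do so by examining the word map at infinity.

\begin{lemma}[Long words]\label{long}
Put $j=\lfloor N/10^4\rfloor$. If $w\in F_2$ has reduced length $\ell\geq1$, then
\[ \P\big(\rk(w(a,b)-1)<j\big)\leq Q^{-cN}+(\ell j/q)^j. \]
\end{lemma}

\begin{proof}
Write $a=a_1u(X)a_2$ and $b=b_1u(X)b_2$, where $a_1,a_2,b_1,b_2\in\tG$ and $X\in\mathcal X$ are random. This does not change the law of $(a,b)$. We get
\[ w(a,b)=h_0\,u(\pm X)\,h_1\,u(\pm X)\cdots h_{\ell-1}\,u(\pm X)\,h_\ell. \]
Each of $h_1,\dots,h_{\ell-1}$ is one of twelve elements, such as $a_2a_1$ or $a_2b_2^{-1}$, which correspond to the reduced words of length two. Each of these twelve elements $h$ is uniform in $\tG$. Let $\mathcal J$ be the list of the twelve matrices $\omega h\iota$, and put $J_i=\omega h_i\iota$. As a function of $X$, the matrix $w(a,b)-1$ is a polynomial of degree at most $\ell$, whose homogeneous part of degree $\ell$ is
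\[ T(X)=\pm h_0\,\iota\,XJ_1XJ_2\cdots J_{\ell-1}X\,\omega\,h_\ell. \]

By Lemma \ref{orbit}, the $i$-th column $\omega he_i$ of $\omega h\iota$ lies in the span of the previous columns with probability at most $Q^{2i+2-m_0}$. Summing over $i\leq m_0/4$, we see that with high probability every $J\in\mathcal J$ has rank at least $\lfloor N/40\rfloor$. Fix $a_1,a_2,b_1,b_2$ with this property. Let $K$ be the algebraic closure of $\F$, and put $\mathcal X_K=\mathcal X\otimes_{\F_q}K$.

\emph{We claim that there is a $j$-dimensional subspace $\mathcal L\subset\mathcal X_K$ such that $\rk T(X)\geq j$ for all non-zero $X\in\mathcal L$.} To prove this we choose $m_0\times2$ matrices $B_1,\dots,B_{2j}$ over $K$ such that, for every $J\in\mathcal J$,
\[ B_i^{\mathsf T}JB_l=0\quad(i\neq l),\qquad\det(B_i^{\mathsf T}JB_i)\neq0. \]
Given $B_1,\dots,B_{i-1}$, the first condition confines the columns of $B_i$ to a subspace $Y$ of codimension at most $48(i-1)$. On $Y$, each bilinear form $J$ has rank at least $\lfloor N/40\rfloor-192j\geq2$. The polynomial $J(y,z)$ on $Y\times Y$ is then irreducible and involves both $y$ and $z$, so the non-zero polynomial $J(y,z)J(z,y)$ differs from $J(y,y)J(z,z)$. A generic pair of columns in $Y$ thus satisfies the second condition for all twelve $J$.

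Let $\Sigma=\left(\begin{smallmatrix}0&1\\ \pm1&0\end{smallmatrix}\right)$, with the plus sign if $\tG=\Sp(V)$ and the minus sign otherwise. For $s\in K^{2j}$ put $X_s=\sum_is_iB_i\Sigma B_i^{\mathsf T}\in\mathcal X_K$. If $B=(B_1|\cdots|B_{2j})$, then each $B^{\mathsf T}JB$ is block diagonal with invertible $2\times2$ blocks; in particular $B$ is injective. It follows that the ranks of $X_s$ and of $T(X_s)$ are both twice the number of non-zero coordinates of $s$. Now let $s$ range over the values of the polynomials of degree less than $j$ at $2j$ distinct points of $K$. Every non-zero such $s$ has more than $j$ non-zero coordinates, and the claim follows.

The $j\times j$ minors of $w(a,b)-1$ have degree at most $\ell j$ in $X$. Their parts of degree $\ell j$ are the minors of $T(X)$, which have no common zero on the $(j-1)$-dimensional projective space $\mathbf P(\mathcal L)$. The same is therefore true for $j$ generic $K$-linear combinations $P_1,\dots,P_j$ of the minors. Let $Z\subset\mathcal X_K$ be the common zero set of $P_1,\dots,P_j$. The points at infinity of $Z$ avoid $\mathbf P(\mathcal L)$, so $Z$ has codimension at least $j$. By B\'ezout's inequality the degrees of its components sum to at most $(\ell j)^j$.

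An irreducible affine variety over $K$ of dimension $e$ and degree $d$ has at most $dq^e$ points with coordinates in $\F_q$, as one sees inductively by slicing along a non-constant coordinate. Hence $\P(X\in Z)\leq(\ell j/q)^j$. Finally, $\rk(w(a,b)-1)<j$ implies $X\in Z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vectors} when $q\geq N^8$]
Let $S=(a,b)$ and $n=\lceil N\log Q\rceil$, so that $nj\leq N^2\log q\leq q^{1/2}$. By \eqref{char}, Kesten's bound for the trivial word, and Lemma \ref{long},
\[ \E\tr\pi_1(\mu_S^n)\leq\varrho^n+Q^{-j}+Q^{-cN}+q^{-j/2}\leq Q^{-2c_3N} \]
for some $c_3\leq1$. So with high probability $\tr\pi_1(\mu_S^n)\leq Q^{-c_3N}$. Then \eqref{heat} gives $\nu_1(S,c_3/4)\leq Q^{-c_3N/2}$. This remains true when a third element is added to $S$.
\end{proof}

\section{The action on tuples of vectors}\label{tuples-sec}

\begin{proof}[Proof of Proposition \ref{tuples}]
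Fix a triple $S$ satisfying the conclusion of Proposition \ref{vectors}, and an integer $1\leq t\leq\gamma N/96$. We apply Proposition \ref{step} with
\[ n=\lceil4\gamma\eps_0^{-1}N\log Q\rceil,\qquad M=t,\qquad m=4\lfloor\gamma N/(96t)\rfloor, \]
so that $\gamma N/48\leq Mm\leq\gamma N/24$. Once again we argue in $V$, the argument in $V^*$ being identical.

Let $g,g'$ be independent with law $\mu_S^{2n}$, and for $v\in V$ put $\psi(v)=\max_{y\in V}\P(gv=y)$. By \eqref{heat},
\[ \E_{v\in V}\,\psi(v)^2\leq\E_{v\in V}\,\P(gv=g'v)=\tr\pi_1(\mu_S^{4n})\leq2Q^{-\gamma N}. \]
Every orbit of non-zero vectors has at least $Q^{N-4}$ elements, by Lemma \ref{orbit}. So the mean of $\psi$ on such an orbit is at most $Q^{3-\gamma N/2}$.

Fix $x$ and $\mathcal C$, and put $\Psi(\tau)=\sum_{0\neq v\in U_\tau}\psi(v)$. The mean of $\Psi$ on $\mathcal C$ is at most $Q^{m+3-\gamma N/2}$. By Markov's inequality, all but a proportion $2Q^{-\gamma N/10}$ of the $\tau\in\mathcal C$ satisfy
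\[ \Psi(\tau)\leq Q^{-\gamma N/3}\qquad\text{and}\qquad\Psi(x\tau x^{-1})\leq Q^{-\gamma N/3}. \]

Fix such a $\tau$, and call step $i$ bad if $p_iU_\tau$ has non-zero intersection with $\sum_{1\leq l<i}p_lU_\tau$. By \eqref{prefix}, this means that $g_i$ sends a non-zero vector of $U_\tau$ (for even $i$) or of $xU_\tau=U_{x\tau x^{-1}}$ (for odd $i$) into a subspace of dimension at most $2Mm$ determined by $g_1,\dots,g_{i-1}$. The conditional probability of this is at most
\[ Q^{2Mm}Q^{-\gamma N/3}\leq Q^{-\gamma N/4}. \]
If at most $M/2$ steps are bad, then $\dim\sum_ip_iU_\tau\geq\frac32Mm$. Using \eqref{tail}, and taking account of both $V$ and $V^*$, we find that the hypothesis of Proposition \ref{step} holds with
\[ \beta=4Q^{-\gamma N/10},\qquad\theta=2\cdot4^tQ^{-\gamma tN/8}. \]

Take $\eta=\eps_0/10^4$. As $n\leq5\gamma\eps_0^{-1}N\log Q$, we conclude that with high probability a random $x$ satisfies
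\[ \nu_t\big((S,x),\tfrac\eta{144}\big)^2\leq4^tQ^{\gamma tN/500}\big(2\cdot4^tQ^{-\gamma tN/8}+Q^{-\gamma tN/48}\big)\leq Q^{-\gamma tN/100}. \]
There are fewer than $N$ values of $t$, so with high probability this holds for all of them. The proposition follows with $\eps_1=\eta/144$ and $\kappa=\gamma/200$.
\end{proof}

\section{Irreducible representations}\label{final-sec}

We use three results from the literature.

\begin{itemize}
\item[(i)] (Larsen--Tiep \cite[Theorem A]{lt}.) There is an absolute constant $c_0>0$ such that
\[ |\chi(g)|\leq\chi(1)^{1-c_0\log|g^H|/\log|H|} \]
for every finite quasisimple group of Lie type $H$, every irreducible character $\chi$ of $H$ and every $g\in H$. Here $g^H$ is the conjugacy class of $g$.
\item[(ii)] (Landazuri--Seitz \cite{ls}.) For large $N$, every non-trivial irreducible representation of $G$ has dimension at least $Q^{N/3}$.
\item[(iii)] (Liebeck--Pyber \cite{lp}.) The group $G$ has at most $(6q)^r\leq Q^{4N}$ conjugacy classes.
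\end{itemize}

To apply (i) we need a well-known lower bound for class sizes, which we prove for completeness.

\begin{lemma}\label{class}
Let $0<\zeta\leq1/4$, and let $N$ be large in terms of $\zeta$. If $g\in\tG$ has $\rk(g-\lambda)>\zeta N$ for all $\lambda\in\F$, then $|g^{\tG}|\geq|\tG|^{\zeta/10}$.
\end{lemma}

\begin{proof}
Put $j=\lfloor\zeta N/4\rfloor$. If $\dim D\leq2j$, then at most $Q^{1+2j+N-\zeta N}$ vectors $v$ satisfy $gv\in D+\F v$. We can therefore choose $v_1,\dots,v_j$ one at a time so that $v_1,gv_1,\dots,v_j,gv_j$ are independent. Reveal a random $x\in\tG$ on these vectors in order. If $x$ commutes with $g$, then each $x(gv_i)$ is determined by $xv_i$. By Lemma \ref{orbit}, this has probability at most $Q^{-jN/2}\leq|\tG|^{-\zeta/10}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{irreps}]
A random quadruple in $G$ is the image of a random quadruple $S$ in $\tG$, and we may assume that $S$ satisfies the conclusion of Proposition \ref{tuples}. Let $\rho$ be a non-trivial irreducible representation of $G$, viewed as a representation of $\tG$. Write its dimension as $d=Q^{\ell N}$. By (ii) and the bound $d^2\leq|G|$, we have $1/3\leq\ell\leq N/2$. Put
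\[ t=\lceil\kappa\ell\rceil,\qquad n=\lceil8\kappa\eps_1^{-1}tN\log Q\rceil. \]
Then $t\leq\kappa N$ and $t\leq4\ell$, so that $n=O(\log d)$.

Let $g,g'$ be independent with law $\mu_S^n$. By \eqref{char} and \eqref{heat},
\[ \E\,Q^{-t\rk(g-g')}=\tr\pi_t(\mu_S^{2n})\leq2Q^{-\kappa tN}. \]
Hence, for each $\lambda\in\F$,
\[ \P\big(\rk(g-\lambda)\leq\kappa N/4\big)^2\leq\P\big(\rk(g-g')\leq\kappa N/2\big)\leq2Q^{-\kappa tN/2}. \]
Summing over $\lambda$, we see that Lemma \ref{class} applies to $g$ with $\zeta=\kappa/4$, except with probability at most $Q^{-\kappa tN/5}\leq d^{-\kappa^2/5}$. By (i),
\[ \tr\rho(\mu_S^n)\leq d^{-c_0\kappa/40}+d^{-\kappa^2/5}\leq d^{-2\alpha} \]
for an absolute $\alpha>0$. Choose an absolute $\eps_2>0$ so small that $e^{\eps_2n}\leq d^\alpha$. Then \eqref{heat} gives $\nu_\rho(S,\eps_2)\leq d^{-\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
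Suppose first that the rank is large. Fix a quadruple $S$ satisfying the conclusion of Proposition \ref{irreps}. Put $L=\lceil16/\alpha\rceil$, and let $y_1,\dots,y_L\in G$ be random. Given a non-trivial irreducible representation $\rho$ of dimension $d$, let $P$ be the spectral projection of $\Delta_S$ for $[0,\eps_2]$, and put
\[ R_\rho=P\rho(y_1)P\rho(y_2)\cdots P\rho(y_L)P. \]
By Schur orthogonality, $\E_y\|A\rho(y)B\|_{\mathrm{HS}}^2=d^{-1}\|A\|_{\mathrm{HS}}^2\|B\|_{\mathrm{HS}}^2$ for all operators $A,B$. Applying this $L$ times and using (ii), we get
\[ \E\|R_\rho\|_{\mathrm{HS}}^2=d\,\nu_\rho(S,\eps_2)^{L+1}\leq d^{-15}\leq Q^{-5N}. \]
By Markov's inequality and (iii), with probability at least $1-4Q^{-N}$ we have $\|R_\rho\|<\frac12$ for all non-trivial $\rho$. Assume this.

Put $S'=(S,y_1,\dots,y_L)$ and $\eps_3=\eps_2/(4L+2)^2$. If a unit vector $v$ had $\langle\Delta_{S'}v,v\rangle\leq\eps_3$, then each of the $2L+1$ contractions whose product is $R_\rho$ would move $v$ by at most $1/(4L+2)$. This would give $\|R_\rho v\|\geq\frac12$, a contradiction. We have shown that, with high probability, a random $(L+4)$-tuple $S'$ has $\Delta_{S'}\geq\eps_3$ in every non-trivial irreducible representation of $G$.

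To obtain two-sided expansion, put $k_0=L+5$ and let $x_1,\dots,x_{k_0}$ be random. The elements $x_1^{-1}x_i$, $i\geq2$, form a random $(L+4)$-tuple. So with high probability, for every non-trivial irreducible $\rho$ and every unit vector $v$,
\[ \Big\|\sum_i\rho(x_i)v\Big\|^2=k_0^2-\sum_{i<l}\|\rho(x_i)v-\rho(x_l)v\|^2\leq k_0^2-\eps_3. \]
The adjoint operator has the same norm, so $(x_1,\dots,x_{k_0})$ is $\eps_3/(2k_0^2)$-expanding.

The remaining groups have rank bounded by an absolute constant. For them \cite[Theorem 1.2]{bggt} applies to $(x_1,x_2)$, and adding $k_0-2$ elements reduces the gap by a factor of at most $k_0/2$. This proves the theorem for $k=k_0$.

Finally, for $k>k_0$, form $\lfloor k/k_0\rfloor$ disjoint blocks of $k_0$ elements. By Markov's inequality, with probability at least $1-2C|G|^{-\delta/r}$ at least half of the blocks are $\eps$-expanding. These blocks contain at least $k/4$ of the elements, so the whole tuple is $\eps/4$-expanding. Adjusting $C$ and $\eps$ completes the proof.
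\end{proof}

\begin{thebibliography}{99}

\bibitem{ar} N. Alon and Y. Roichman, \emph{Random Cayley graphs and expanders}, Random Structures Algorithms 5 (1994), 271--284.

\bibitem{bb} O. Becker and E. Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

\bibitem{bg} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\F_p)$}, Ann. of Math. 167 (2008), 625--642.

\bibitem{bggt} E. Breuillard, B. Green, R. Guralnick and T. Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015), 1367--1434.

\bibitem{suzuki} E. Breuillard, B. Green and T. Tao, \emph{Suzuki groups as expanders}, Groups Geom. Dyn. 5 (2011), 281--299.

\bibitem{bs} A. Broder and E. Shamir, \emph{On the second eigenvalue of random regular graphs}, Proc. 28th FOCS (1987), 286--294.

\bibitem{eberhard} S. Eberhard, \emph{Diameter of classical groups generated by transvections}, arXiv:2308.07086.

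\bibitem{ej} S. Eberhard and U. Jezernik, \emph{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. 227 (2022), 149--210.

\bibitem{ghs} M. Garonzi, Z. Halasi and G. Somlai, \emph{On the diameter of Cayley graphs of classical groups with generating sets containing a transvection}, arXiv:2203.03323.

\bibitem{kln} M. Kassabov, A. Lubotzky and N. Nikolov, \emph{Finite simple groups as expanders}, Proc. Natl. Acad. Sci. USA 103 (2006), 6116--6119.

\bibitem{kesten} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959), 336--354.

\bibitem{kl} P. Kleidman and M. Liebeck, \emph{The subgroup structure of the finite classical groups}, London Math. Soc. Lecture Note Ser. 129, Cambridge Univ. Press, 1990.

\bibitem{ls} V. Landazuri and G. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra 32 (1974), 418--443.

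\bibitem{lt} M. Larsen and P. H. Tiep, \emph{Uniform character bounds for finite classical groups}, Ann. of Math. 200 (2024), 1--70; arXiv:2403.09046.

\bibitem{lp} M. Liebeck and L. Pyber, \emph{Upper bounds for the number of conjugacy classes of a finite group}, J. Algebra 198 (1997), 538--562.

\bibitem{lw} A. Lubotzky and B. Weiss, \emph{Groups and expanders}, in Expanding graphs (Princeton, 1992), DIMACS Ser. 10, Amer. Math. Soc., 1993, 95--109.

\bibitem{reiner} A. Reiner, \emph{Symmetric groups as cubic expanders}, arXiv:2612.47259.

\bibitem{sx} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991), 207--227.

\end{thebibliography}

\end{document}
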